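# Log–log blow-up for the mass-critical NLS is unstable in $L^2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** The log–log blow-up regime of the focusing mass-critical NLS is known to be stable in $H^s$ for every $s>0$. We show that it is unstable in the critical space $L^2$, in every dimension $d\ge2$ in which the Merle–Raphaël spectral property holds. An arbitrarily small $L^2$ change of the initial data removes the singularity. In particular, every $H^1$ log–log datum of mass below twice that of the ground state is an $L^2$ limit of data whose solutions are global and scatter. The set of all log–log data, of any mass and regularity, is meagre in $L^2$.

## 1. Introduction

Let $d\ge2$, $p=2+\frac4d$ and $F(u)=|u|^{p-2}u$. We consider
$$iu_t+\Delta u+F(u)=0,\qquad u(0)=u_0\in L^2(\mathbb R^d).\tag{NLS}$$
The mass, energy and momentum are
$$M=\|u\|_2^2,\qquad E=\tfrac12\|\nabla u\|_2^2-\tfrac1p\|u\|_p^p,\qquad P=\operatorname{Im}\int\bar u\nabla u.$$
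Let $T(u_0)$ be the forward lifespan and $S_I(u)=\int_I\|u\|_p^p\,dt$. A solution *scatters* if it is global forward in time and $S_{[0,\infty)}(u)<\infty$. Let $Q$ be the ground state, $\Delta Q-Q+F(Q)=0$, and put
$$\mathcal Q_\lambda=\Big\{e^{i\gamma}\lambda^{-d/2}Q\big(\tfrac{\cdot-X}{\lambda}\big):\gamma\in\mathbb R,\ X\in\mathbb R^d\Big\},\qquad \lambda_{\rm LL}(s)=\sqrt{\frac{2\pi s}{\log|\log s|}}.$$

A solution is **log–log** if $T=T(u_0)<\infty$ and, for some $u^*\in L^2$,
$$\operatorname{dist}_{L^2}\big(u(t)-u^*,\ \mathcal Q_{\lambda_{\rm LL}(T-t)}\big)\to0\quad\text{as }t\to T.$$
In that case $M(u^*)=M(u_0)-M(Q)$.

As in the existing log–log theory, **we assume the spectral property** recalled in Section 2. It has been verified, with numerical assistance, for $2\le d\le10$ [FMR, YRZ].

### Known results

After Perelman's construction in dimension one [P], Merle and Raphaël [MR, R] proved the following for $H^1$ data with $M<M(Q)+\alpha^*$, where $\alpha^*>0$ is small.

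* Negative energy implies log–log blow-up.
* The set of log–log data is open in $H^1$.
* A finite-time blow-up solution is either log–log or satisfies $\|\nabla u(t)\|_2\gtrsim(T-t)^{-1}$.

Colliander and Raphaël [CR] proved stability in $H^s$ for all $s>0$ when $d=2$. Ma, Miao, Song and Zheng [MMSZ] proved it for $d\ge3$.

At $s=0$, Fan and Mendelson [FM] proved stability with high probability under structured random perturbations in $d=2$. They describe deterministic $L^2$ stability as a long-standing open question and suggest that it may fail. Approximation by scattering solutions was known for the Bourgain–Wang solutions [MRS], which belong to the fast regime and are unstable already in $H^1$. For general $L^2$ data, Kwak and Kwon [KK] recently excluded self-similar blow-up and proved a log–log bound in the radial case.

### New results

**Theorem 1.** *Let $u$ be an $H^1$ log–log solution, of any mass, with blow-up time $T$ and profile $u^*$. Let $0<T'\le\infty$ be such that the solution with datum $u^*$ has $S_{[0,T')}<\infty$. Then $u(0)$ is an $L^2$ limit of data in $C_c^\infty$ whose solutions exist on $[0,T+T')$ and have $S_{[0,T+T')}<\infty$.*

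*In particular, if $M(u)<2M(Q)$, then $u(0)$ is an $L^2$ limit of scattering data.*

Thus the $L^2$ closure of the scattering set contains every negative-energy $H^1$ datum with $M<M(Q)+\alpha^*$. It also contains the $H^s$-open sets of log–log data in [CR, MMSZ], because $H^1$ is dense in them. So the range $s>0$ in those papers is sharp.

**Theorem 2.**

*(a) The set of all $u_0\in L^2$ whose solution is log–log is meagre in $L^2$.*

*(b) For all $u_0$ in a residual subset of $\{M<M(Q)+\alpha^*\}\subset L^2$, either $T(u_0)=\infty$ or*
$$\limsup_{t\to T}\frac{\log S_{[0,t]}(u)}{|\log(T-t)|}\ge1.$$

The exponent $1$ is that of pseudo-conformal blow-up; for log–log solutions it is $0$. We do not treat $d=1$. Nor do we prove that scattering data are dense in $\{M<M(Q)+\alpha^*\}$. By Theorem 1, that would follow if the fast regime had empty interior in $H^1$.

Both theorems follow from one robust statement.

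**Theorem 3.** *For all $\epsilon>0$ and $K_0<\infty$ there is $\sigma>0$ with the following property. Let $u$ be an $H^1$ solution on $[0,T)$, $T<\infty$, and let $\phi\in C_c^\infty$ satisfy*
$$\operatorname{dist}_{L^2}\big(u(t)-\phi,\ \mathcal Q_{\lambda_{\rm LL}(T-t)}\big)\le\sigma\quad\text{for all $t$ close to $T$}.\tag{1.1}$$
*Suppose that the solution with datum $\phi$ has $S_{[0,T')}\le K_0$, where $0<T'\le\infty$. Then there is a solution $\tilde u$ with $\|\tilde u(0)-u(0)\|_2\le\epsilon$ and $S_{[0,T+T'-\epsilon)}(\tilde u)<\infty$.*

### Idea of the proof

Near the blow-up time, the collapsing core has mass $M(Q)+o(1)$. We hit it with three small, fast beams whose frequencies form a rectangle with $0$. Four-wave mixing removes a definite amount of mass from the core, which then disperses (Section 3). This is the resonance used on the torus in [CKSTT].

The main difficulty is that the beams are present from the start. They perturb the collapse over an unbounded rescaled time, and so they move their own target. In Section 6 we show, using a barrier argument built on the local virial estimate of [MR], that they cannot reverse the collapse before they arrive. We then aim them by a topological argument (Section 7). Such arguments were used to prescribe log–log blow-up points in [F].

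## 2. Preliminaries

Write $\langle f,g\rangle=\operatorname{Re}\int f\bar g$ and $\Lambda=\frac d2+y\cdot\nabla$. Derivatives of $F$ and of $\Phi(u)=|u|^p/p$ are taken on $\mathbb C=\mathbb R^2$. Put $\kappa=\min(\frac13,\frac4d)$. We use $e^{-2|y|}\lesssim Q\lesssim e^{-|y|}$ and $|\nabla^kQ|\lesssim_k Q$.

**Lemma 2.1 (stability).** *Let $iV_t+\Delta V+F(V)=g$ on $I\ni t'$, with $S_I(V)\le S$. Let $w_0\in L^2$, and suppose that*
$$\epsilon_0:=\|e^{i(t-t')\Delta}w_0\|_{L^p_{t,x}}+\|g\|_{L^1_tL^2_x+L^{p'}_{t,x}}\le e^{-C(1+S)}.$$
*Then the solution with $u(t')=V(t')+w_0$ exists on $I$, and*
$$\|u-V-e^{i(t-t')\Delta}w_0\|_{L^\infty_tL^2_x\cap L^p_{t,x}}\le e^{C(1+S)}\epsilon_0 .$$

This is the standard Strichartz argument on $O(1+S)$ subintervals; see [TVZ]. It implies that $T(\cdot)$ is lower semicontinuous on $L^2$ and that $S_I<\infty$ is an open condition.

For $\varepsilon=\varepsilon_1+i\varepsilon_2\in H^1$, put $\mathcal E=\int|\nabla\varepsilon|^2+|\varepsilon|^2e^{-|y|}$. By the weighted Poincaré inequality, $\int|\varepsilon|^2e^{-c|y|}\lesssim_c\mathcal E$ for every $c>0$. Let
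$$L_+=-\Delta+1-(p-1)Q^{p-2},\qquad L_-=-\Delta+1-Q^{p-2},$$
$$H(\varepsilon)=\int|\nabla\varepsilon|^2+\frac2d\int Q^{p-3}(y\cdot\nabla Q)\big((p-1)\varepsilon_1^2+\varepsilon_2^2\big).$$

The **spectral property** states that $H(\varepsilon)\ge c\,\mathcal E$ whenever $\varepsilon_1\perp Q,\Lambda Q,yQ$ and $\varepsilon_2\perp\Lambda Q,\Lambda^2Q,\nabla Q$.

Put $\Pi(\varepsilon)=\langle\varepsilon_1,Q\rangle^2+\langle\varepsilon_1,|y|^2Q\rangle^2+|\langle\varepsilon_1,yQ\rangle|^2+\langle\varepsilon_2,\Lambda^2Q\rangle^2$. We use the spectral property through its known consequence ([MR]; see [MMSZ, §3.2])
$$\tilde H(\varepsilon):=H(\varepsilon)-\frac{\langle\varepsilon_1,L_+\Lambda^2Q\rangle\langle\varepsilon_1,\Lambda Q\rangle}{\|\Lambda Q\|_2^2}\ge c\,\mathcal E-C\big(\Pi(\varepsilon)+\langle\varepsilon_2,\Lambda Q\rangle^2+|\langle\varepsilon_2,\nabla Q\rangle|^2\big).\tag{2.1}$$
We also use Weinstein's inequalities [W]:
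$$\langle L_+\varepsilon_1,\varepsilon_1\rangle+\langle L_-\varepsilon_2,\varepsilon_2\rangle\ge c\|\varepsilon\|_{H^1}^2-C\,\Pi(\varepsilon),\tag{2.2}$$
$$E(f)\ge\tfrac12\big(1-(M(f)/M(Q))^{2/d}\big)\|\nabla f\|_2^2.\tag{2.3}$$

## 3. Three small beams destroy a soliton

For small $\delta>0$, let $\psi>0$ minimize $E(\psi)+\frac18\|x\psi\|_2^2$ subject to $\|\psi\|_2=\delta$. A minimizer exists by (2.3) and compactness, and it solves
$$-\Delta\psi+\tfrac14|x|^2\psi-F(\psi)=\omega\psi.$$
As $\delta\to0$, we have $\omega\to d/2$, and $\psi/\delta$ tends to the normalized Gaussian $\psi_0=c\,e^{-|x|^2/4}$. The convergence is uniform by elliptic regularity. The maximum principle, and Harnack and interior estimates on balls of radius $\langle x\rangle^{-1}$, give
$$\psi\le C\delta e^{-|x|^2/5},\qquad|\nabla^k\psi|\le C_k\langle x\rangle^k\psi.\tag{3.1}$$
By the lens transform,
$$A(t,x)=\langle t\rangle^{-d/2}\psi\big(x/\langle t\rangle\big)\exp\Big(\frac{it|x|^2}{4\langle t\rangle^2}-i\omega\arctan t\Big)$$
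solves (NLS).

Let $v$ be large, and fix for the rest of the paper
$$L=v^{3/2},\qquad\eta=e^{-v^{7/4}}.$$
Thus $e^{-cv^2}\ll\eta^C$ and $\eta^c\ll e^{-CL}$ for all fixed $c,C>0$.

Take $\xi_1=e_1$, $\xi_2=e_2$, $\xi_3=e_1+e_2$, and $c_1=c_2=1$, $c_3=-i$. The three beams are the exact solutions
$$B_j=c_je^{i\theta_j}A(t,x-2vt\xi_j),\qquad\theta_j=v\xi_j\cdot x-v^2|\xi_j|^2t.$$
Note the resonance $\theta_3=\theta_1+\theta_2$. Put $B=B_1+B_2+B_3$ and $B_0=e^{it}Q$.

**Proposition 3.1.** *Fix $\delta$ small. There is $t_1\ge1$ such that, for large $v$, the solution $U$ with $U(-L)=B_0(-L)+B(-L)$ is global forward in time and satisfies*
$$S_{[-L,\infty)}(U)\le CL,\qquad\|U(t)\|_p^p\le C_\delta\,v\,t^{-2}\quad(t\ge t_1).$$

*Proof.* The time $t_1$ is fixed in Step 4, independently of $v$. Here $o(1)$ refers to $v\to\infty$.

**Step 1: approximation.** Let $R=B_0+B$, $g=F(R)-\sum_{j=0}^3F(B_j)$ and $w=U-R$. Since the $B_j$ are bounded, $|g|\le C\sum_{j\ne j_0}|B_j|$ for every $j_0$. The four centres are at mutual distance at least $2v|t|$. Taking for $j_0$ the nearest centre gives
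$$\|g(t)\|_2\le C\big(e^{-cv|t|}+e^{-cv^2}\big).$$
Iterating Lemma 2.1 on unit intervals costs a factor $e^{C|t|}$. Hence
$$\|w(-1)\|_2\le e^{-cv},\qquad\|w\|_{L^\infty L^2\cap L^p([-1,t_1])}\le C_{t_1}/v.\tag{3.2}$$

**Step 2: the first-order change of mass.** The identity $F'(B_0)(iB_0)=iF(B_0)$ gives
$$\tfrac d{dt}\langle w,B_0\rangle=\langle ig,B_0\rangle+\big\langle i\big(F(R+w)-F(R)-F'(B_0)w\big),B_0\big\rangle.$$
The last term is at most $C\int Q|w|(|B|^\kappa+|w|^\kappa+|w|^{p-2})$. By (3.2), its integral over $[-1,t_1]$ is $o(1/v)$.

In the first term put $t=s/v$. Then $\theta_j=v(x_j-s)$ for $j=1,2$, and the amplitudes of the beams tend to $a_j=\psi(x-2s\xi_j)$. The integrand is dominated by $CQ\sum_{j\ge1}e^{-c|x-2s\xi_j|^2}$. By the Riemann–Lebesgue lemma we may average over $(\theta_1,\theta_2)$. This gives
$$\langle w,B_0\rangle(t_1)=-\frac{\mathfrak m+o(1)}v,\qquad\mathfrak m=\iint Q\,\mathcal I\,dx\,ds,\tag{3.3}$$
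where
$$\mathcal I=\frac1{4\pi^2}\operatorname{Im}\int_{\mathbb T^2}F\big(Q+a_1e^{i\theta_1}+a_2e^{i\theta_2}-ia_3e^{i(\theta_1+\theta_2)}\big)\,d\theta.$$

**Step 3: $\mathfrak m>0$.** If one $a_j$ vanishes, the other two phases are independent, and $\mathcal I=0$ by conjugation symmetry. Hence $|\mathcal I|\le C\min a_j$ everywhere, and $|\mathcal I|\le CQ^{p-4}a_1a_2a_3$ where $\sum a_j\le Q/2$. Where $\sum a_j>Q/2$ we have $Q\le C\delta$. In all cases,
$$|\mathcal I|\le C\delta^2Q^{-2}\min a_j\le C\delta^3Q^{-2}e^{-c(|x|^2+s^2)}.$$
Now expand $F(Q+\zeta)=(Q+\zeta)^k(Q+\bar\zeta)^{k-1}$, with $k=p/2$. The coefficient of $a_1a_2a_3$ in the average is
$$k(k-1)\big[(k-1)\bar c_3+(k-2)c_3\big]Q^{p-4},$$
whose imaginary part is $k(k-1)Q^{p-4}$. By dominated convergence,
$$\lim_{\delta\to0}\delta^{-3}\mathfrak m=k(k-1)\iint Q^{p-3}\prod_{j=1}^3\psi_0(x-2s\xi_j)\,dx\,ds>0.$$

**Step 4: the mass is not recovered.** Choose smooth functions $\chi_j$ of $x/(vt)$, with values in $[0,1]$, such that:

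* $\chi_1^2+\chi_2^2=1$;
* $\chi_1=1$ for $|x|\le vt/2$, and $\chi_1=0$ for $|x|\ge vt$;
* $\chi_3=0$ for $|x|\le vt/4$, and $\chi_3=1$ for $|x|\ge vt/2$.

By (3.2) and (3.3), at time $t_1$,
$$\|\chi_1U\|_2^2\le M(Q)-\frac{2\mathfrak m+o(1)}v,\qquad\|\chi_3U\|_2\le3\delta+o(1).$$

Let $Z=e^{-i|x|^2/4t}U$. The pseudo-conformal energy
$$\|(x+2it\nabla)U\|_2^2-\tfrac8pt^2\|U\|_p^p=8t^2E(Z)$$
is conserved. At $t=-L$ the overlaps of the $B_j$ are $O(e^{-cv^2})$, so it equals $\sum_j\|xB_j(0)\|_2^2+o(1)$. Hence $E(Z)\le Ct^{-2}$.

Suppose that on $[t_1,t]$ we have $\|\chi_1U\|_2^2\le M(Q)-\mathfrak m/v$ and $\|\chi_3U\|_2\le4\delta$. Then
$$\int\chi_2^2|U|^p\le C\delta^{4/d}\big(\|\nabla(\chi_2Z)\|_2^2+(vt)^{-2}\big).$$
For $d\ge3$ this follows from the Hölder and Sobolev inequalities. For $d=2$, apply $\|f\|_2\le C\|\nabla f\|_1$ to $f=\chi_2|Z|^2$.

Use $1-\chi_1^p\le\frac p2\chi_2^2$, the IMS localization formula, and (2.3) for $\chi_1Z$. We obtain
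$$\frac{c\,\mathfrak m}v\|\nabla(\chi_1Z)\|_2^2+\frac14\|\nabla(\chi_2Z)\|_2^2\le\frac C{t^2}.\tag{3.4}$$
For any bounded smooth $\chi$ with bounded gradient,
$$\frac d{dt}\int\chi\big(\tfrac x{vt}\big)|U|^2=\frac2{vt}\operatorname{Im}\int(\nabla\chi)\big(\tfrac x{vt}\big)\cdot\bar Z\nabla Z.$$
Since $\chi_2\operatorname{Im}(\bar Z\nabla Z)=\operatorname{Im}(\bar Z\nabla(\chi_2Z))$, (3.4) gives
$$\Big|\frac d{dt}\|\chi_1U\|_2^2\Big|=\Big|\frac d{dt}\|\chi_2U\|_2^2\Big|\le\frac C{vt^2},\qquad\Big|\frac d{dt}\|\chi_3U\|_2^2\Big|\le\frac C{\sqrt{\mathfrak mv}\;t^2}.$$
Here $C$ does not depend on $t_1$. Choose $t_1\ge2C/\mathfrak m$, and then $v$ large. Both bootstrap assumptions improve, so (3.4) holds throughout the lifespan. By the Gagliardo–Nirenberg inequality, $\|U\|_p^p\le C\|\nabla Z\|_2^2\le C_\delta vt^{-2}$. Together with Step 1, this proves the proposition. ∎

## 4. A compactly supported incoming wave

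For $t\le-L$, write $r=-t$ and $\Omega_t=\{vr\le|x|\le4vr\}$.

**Lemma 4.1.** *There is $W\in C^3((-\infty,-L]\times\mathbb R^d)$, with $W(t)$ supported in $\Omega_t$, such that*
$$\|W\|_2\le2\delta,\qquad|W|\le Cr^{-d/2},\qquad\|W(-L)-B(-L)\|_2\le\eta^3.$$
*The functions $f=iW_t+\Delta W+F(W)$ and $W^\flat=(\partial_t+\frac x{2t}\cdot\nabla)W$ satisfy*
$$|f|+|\nabla f|\le\eta^3r^{-\frac d2-2-\kappa},\qquad|W^\flat|\le Cvr^{-2}|W|^{1-\frac2d}+\eta^3r^{-\frac d2-1-\kappa}.\tag{4.1}$$
*Moreover, the free evolution of $W(-r_0)$ has $L^p_{t,x}$ norm $O(r_0^{-1/p})$ on $t\le-r_0$.*

*Proof.* Let $\mathcal Ta(t,x)=r^{-d/2}e^{-i|x|^2/4r}a(s,y)$, where $s=1/r$ and $y=x/r$. This pseudo-conformal transform preserves the $L^p_{t,x}$ norm, intertwines the free flows, and satisfies
$$(i\partial_t+\Delta)\mathcal Ta+F(\mathcal Ta)=r^{-2}\mathcal T[ia_s+\Delta a+F(a)].$$
A direct computation gives $B_j=c_je^{i\omega\pi/2}\mathcal T[A(s,y+2v\xi_j)]$.

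Let $\chi=\chi_0(y/v)^{10d}$, where $0\le\chi_0\le1$ is smooth, supported in $|y|<\frac12$, and equal to $1$ on $|y|\le\frac14$. The error of $a^0=\chi A$ is
$$f^0(s)=[\Delta,\chi]A+(\chi^{p-1}-\chi)F(A).$$
By (3.1), it is $O(e^{-cv^2})$ in $C^3([0,1]\times\mathbb R^d)$. Put $a=a^0+isf^0(0)$. The error of $a$ is
$$f^0(s)-f^0(0)+is\Delta f^0(0)+F(a)-F(a^0)=O(e^{-cv^2}s^\kappa)\quad\text{in }C^1_y.$$
Define $W=\mathcal T\mathbf a$, where $\mathbf a=e^{i\omega\pi/2}\sum_jc_j\,a(s,y+2v\xi_j)$. The three terms have disjoint supports. This gives all the claims except the last two.

Next, $W^\flat=r^{-1}\mathcal T[\frac d2\mathbf a+\frac12y\cdot\nabla\mathbf a+s\mathbf a_s]$. By (3.1) and the choice of $\chi$, we have $|\nabla_{s,y}a^0|\le C|a^0|^{1-2/d}$. Hence
$$|a|+|\nabla_{s,y}a|\le C|a|^{1-2/d}+Ce^{-cv^2}s^{1/3},$$
which gives the bound on $W^\flat$. Finally, $t\le-r_0$ corresponds to $0<s\le1/r_0$, and $\mathbf a$ is bounded in $H^1\subset L^p$. ∎

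## 5. Modulation with a forcing term

This section adapts the local virial estimate of [MR]. Let $z\in C_tH^1$ solve
$$iz_t+\Delta z+F(z)+\mathcal G=0,\qquad\mathcal G\in C_tL^2,$$
and fix $\phi\in C_c^\infty$. Put $Q_b=Qe^{-ib|y|^2/4}$.

Suppose that $z-\phi$ is $L^2$-close to a soliton of small scale. The implicit function theorem gives $C^1$ parameters, depending continuously on $z\in L^2$, such that
$$z=e^{i\gamma}\lambda^{-d/2}(Q_b+\varepsilon)\big(\tfrac{x-X}\lambda\big),$$
$$\langle\varepsilon,|y|^2Q_b\rangle=\langle\varepsilon,yQ_b\rangle=\langle\varepsilon,i\Lambda Q_b\rangle=\langle\varepsilon,i\Lambda^2Q_b\rangle=0.$$
Let $\varepsilon'=\varepsilon-e^{-i\gamma}\lambda^{d/2}\phi(X+\lambda\,\cdot)$, and set
$$\mu=b^2+\mathcal E+\|\varepsilon'\|_2^2,\qquad D=\mathcal E/\lambda^2,\qquad\beta=b/\lambda,$$
$$N_\phi=(1+\|\phi\|_2^2)\|\nabla\phi\|_2^2+\|\phi\|_p^p+\|\phi\|_\infty^{4/d},\qquad\mathfrak r=N_\phi+\|e^{-|x-X|/4\lambda}\mathcal G\|_2.$$
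The quantity $N_\phi$ scales like the energy. The constants below depend only on $d$.

**Lemma 5.1.** *If $|b|+\|\varepsilon'\|_2+\lambda^2N_\phi$ is small enough, then*
$$\mu\le C\big(|M(z-\phi)-M(Q)|+\lambda^2|E(z)|+\lambda N_\phi^{1/2}\big).\tag{5.1}$$
*If $\mu$ is also small enough, then $\lambda|P(z)|\le1$ and*
$$b_t\ge cD-\tfrac1{100}\beta^2-C\big(|E(z)|+|P(z)|^2+\mathfrak r\big),\tag{5.2}$$
$$\Big|\frac{\lambda_t}\lambda+\frac b{\lambda^2}\Big|\le C(D+\beta^2+\mathfrak r),\qquad|X_t|\le C(\sqrt D+\lambda\mathfrak r).\tag{5.3}$$

*Proof.* Put $\nu=\lambda^2N_\phi$. Call a term *negligible* if, for each $\theta>0$, it is at most $\theta(\mathcal E+b^2)+C_\theta\nu$ once the quantities in the hypothesis are small enough. By Gagliardo–Nirenberg,
$$\|\varepsilon\|_p^p\le C\|\varepsilon'\|_2^{4/d}\mathcal E+C\nu.\tag{5.4}$$
So $\|\varepsilon\|_p^p$ is negligible. By Cauchy–Schwarz, so is $\int\langle y\rangle^4Q^{2/d}|\varepsilon|^{1+p/2}$. Separating the cases $|\varepsilon|\le Q/2$ and $|\varepsilon|>Q/2$ shows two things:

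* the second-order Taylor remainder of $\Phi$ at $Q_b$ is $O(|\varepsilon|^p+Q^{2/d}|\varepsilon|^{1+p/2})$;
* $\mathcal R=F(Q_b+\varepsilon)-F(Q_b)-F'(Q_b)\varepsilon$ satisfies $Q\,|\mathcal R-\frac12F''(Q_b)(\varepsilon,\varepsilon)|\le CQ^{2/d}|\varepsilon|^{1+p/2}$.

**Conserved quantities.** We have $E(Q_b)=\frac{b^2}8\|yQ\|_2^2$ and
$$\Delta Q_b+F(Q_b)=Q_b-ib\Lambda Q_b+\tfrac14b^2|y|^2Q_b.\tag{5.5}$$
Expanding the energy and using the orthogonality conditions gives
$$2\langle\varepsilon,Q_b\rangle=\tfrac14b^2\|yQ\|_2^2+\|\nabla\varepsilon\|_2^2-\langle F'(Q)\varepsilon,\varepsilon\rangle-2\lambda^2E(z)+\text{negligible}.\tag{5.6}$$
Expanding the momentum gives
$$\lambda P(z)=-2\langle\varepsilon_2,\nabla Q\rangle+O\big((|b|+\|\varepsilon'\|_2)\sqrt{\mathcal E}+\sqrt\nu\big).\tag{5.7}$$
By (5.6) and orthogonality, $\Pi(\varepsilon)$ and $\Pi(\varepsilon')$ are at most $C\lambda^2|E(z)|$ plus negligible terms. Now insert (5.6) in
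$$M(z-\phi)-M(Q)=2\langle\varepsilon,Q_b\rangle+\|\varepsilon'\|_2^2+O(\sqrt\nu),$$
and apply (2.2) to $\varepsilon'$. This proves (5.1).

**Modulation equations.** Let $ds=dt/\lambda^2$, $a_1=\lambda_s/\lambda+b$, $a_2=X_s/\lambda$ and $a_3=\gamma_s-1$. By (5.5),
$$\begin{aligned}\varepsilon_s={}&\tfrac i4(b_s+b^2)|y|^2Q_b+(a_1\Lambda+a_2\cdot\nabla-ia_3)(Q_b+\varepsilon)-b\Lambda\varepsilon\\&+i\big(\Delta\varepsilon-\varepsilon+F'(Q_b)\varepsilon+\mathcal R+\tilde{\mathcal G}\big).\end{aligned}$$
Here $\tilde{\mathcal G}$ is the rescaled forcing. It contributes $O(\lambda^2\mathfrak r)$ to each pairing below.

Differentiating the orthogonality conditions gives a small perturbation of an invertible triangular system. Hence
$$|b_s+b^2|+|a_1|+|a_2|+|a_3|\lesssim\sqrt{\mathcal E}+\lambda^2\mathfrak r.$$
Reinsert this bound, and use $L_-(|y|^2Q)=-4\Lambda Q$, $L_-(yQ)=-2\nabla Q$, $L_+\Lambda Q=-2Q$ and (5.6). With $Y=\mathcal E+b^2+\lambda^2\mathfrak r$, we obtain
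$$|a_1|\lesssim Y,\qquad|a_2|\lesssim|\langle\varepsilon_2,\nabla Q\rangle|+Y,\qquad|b_s|+\Big|a_3-\frac{\langle\varepsilon_1,L_+\Lambda^2Q\rangle}{\|\Lambda Q\|_2^2}\Big|\lesssim Y+\lambda^2|E(z)|.$$
This proves (5.3).

**The virial identity.** By scaling and (5.5),
$$(\Delta-1+F'(Q_b))\Lambda Q_b=2Q_b-ib(\Lambda^2+2\Lambda)Q_b+O(b^2\langle y\rangle^4Q).$$
The derivative of $\langle\varepsilon,i\Lambda Q_b\rangle=0$ therefore reads
$$\tfrac14\|yQ\|_2^2(b_s+b^2)=2\langle\varepsilon,Q_b\rangle+\langle\mathcal R,\Lambda Q_b\rangle-a_3\langle\varepsilon,\Lambda Q_b\rangle+O\big((|b_s|+|a_2|+b^2)\sqrt{\mathcal E}+\lambda^2\mathfrak r\big).$$
Insert (5.6). The terms $\frac14b^2\|yQ\|_2^2$ cancel. Moreover,
$$\|\nabla\varepsilon\|_2^2-\langle F'(Q)\varepsilon,\varepsilon\rangle+\tfrac12\langle F''(Q)(\varepsilon,\varepsilon),\Lambda Q\rangle=H(\varepsilon).$$
Using (5.7) and the bounds on $a_2$, $a_3$ and $b_s$, we conclude that
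$$\tfrac14\|yQ\|_2^2\,b_s\ge\tilde H(\varepsilon)-\theta(\mathcal E+b^2)-C_\theta\lambda^2\big(|E(z)|+|P(z)|^2+\mathfrak r\big).$$
Now (5.2) follows from (2.1), (5.7) and the bound on $\Pi(\varepsilon)$. ∎

## 6. The collapse continues until the beams arrive

We begin the proof of Theorem 3. Fix a small $\delta\le\epsilon/3$. Take $v$ large depending on $\delta$ and $K_0$, and set $\sigma=\eta^3$. Let $u$ and $\phi$ be as in the theorem.

### The starting time

By (1.1) and (5.1), Lemma 5.1 applies to $u$ near $T$, with $\mathcal G=0$, $\mu\le C\eta^3$ and $\lambda\sim\lambda_{\rm LL}(T-t)$.

There are times arbitrarily close to $T$ at which $b\ge\lambda^{1/2}$. Otherwise (5.2) and (5.3) would give, for a large constant $C_1$,
$$\big(\log(\lambda e^{C_1b})\big)_t\ge-b/\lambda^2-C\beta^2-C_{u,\phi}\ge-C\lambda^{-3/2}.$$
This would force $\lambda^{3/2}\le C(T-t)$, which is false.

Fix such a time $t_0$, with parameters $\lambda_0,X_0,\gamma_0$. Then fix a scale $\lambda_*\ll\lambda_0$. From now on, $o(1)$ denotes a quantity that is small for large $v$, provided that $\lambda_0$ is small depending on $v,u,\phi$, and $\lambda_*$ is small depending on $t_0$.

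### The perturbed solutions

Consider parameters $\mathbf p=(\tau,x_*,\vartheta)$ with
$$\lambda_0^2/\eta\le\tau-t_0\le\lambda_0^{1/2},\qquad|x_*-X_0|_\infty\le1,\qquad\vartheta\in\mathbb R.\tag{6.1}$$
The *beam frame* is obtained from the original one by the symmetry
$$w\mapsto e^{-i\vartheta}\lambda_*^{d/2}w(\tau+\lambda_*^2t,\ x_*+\lambda_*x).$$
We work in the beam frame unless we say otherwise, and keep the names $u$ and $\phi$. The time $t_0$ becomes $-r_0$, where $r_0=(\tau-t_0)/\lambda_*^2$.

Let $\tilde u$ solve (NLS) with $\tilde u=u+W$ at $t=-r_0$, and put $z=\tilde u-W$. Then $z$ solves the equation of Section 5 with
$$\mathcal G=G+f,\qquad G=F(z+W)-F(z)-F(W).$$
In terms of the modulation parameters of $z$, define
$$\mathfrak g=\max\Big\{0,\ 3-4\lambda,\ \frac{\lambda^2}{1+\eta r}-3,\ \frac{2|X|}r-1\Big\}.$$
By (6.1), $\mathfrak g(-r_0)=0$. The condition $\mathfrak g\le1$ means
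$$\lambda\ge\tfrac12,\qquad\lambda^2\le4(1+\eta r),\qquad|X|\le r.\tag{6.2}$$

**Proposition 6.1.** *As long as $r\ge L$ and $\mathfrak g\le1$, the solution and its decomposition persist, and the following hold.*

*(A) $\mu\le\eta^2$, $\ |(\lambda^2)_t|\le\eta/2$ and $|X_t|\le\eta/\lambda$.*

*(B) $\lambda(t')\le\frac54\lambda(t)$ whenever $t\le t'$.*

*(C) In the original frame, $\int dt/\lambda\le C\lambda_0^{1/8}$.*

*Proof.* We work on an initial interval on which $\mu\le\eta^2$, and we improve this to $\mu=o(\eta^2)$. That suffices for continuation, since $z$ is then bounded in $H^1$.

Put
$$K=\lambda_*^2\lambda_0^{-1/2},\qquad r_1=\lambda_0^{1/8}/\lambda_*.$$
Call $r\ge r_1$ the *far phase* and $r<r_1$ the *near phase*. By scaling and (6.1)–(6.2), for small $\lambda_0$,
$$N_\phi+|E(u)|+|P(u)|^2+(1+M(\phi))r_1^{-2}\le\eta^5K,\qquad\lambda^2K\le1.\tag{6.3}$$
In the near phase, $\|\phi\|_{L^2(|x|\le5vr)}\le\eta$, because this ball has radius at most $5v\lambda_0^{1/8}$ in the original frame.

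**Step 1: the energy and momentum of $z$.** On $|x|\ge vr/2$, (6.2) gives $|x-X|/\lambda\ge cv(v+\sqrt r)$. In this region, both the $H^1\cap L^p$ norm of the $Q_b$ part of $z$ and the weight in $\mathfrak r$ are at most $\eta^3r^{-10}$. Define
$$m=\int_{\Omega_t}|z|^2,\qquad q=\int_{\Omega_t}|z|^p,\qquad\Xi=r^{-2}m+q+\eta^2r^{-2-\kappa}.$$
Then $m\le C\eta^2$ in the near phase, and $m\le C(1+M(\phi))$ always. By (5.4),
$$q\le C\eta^{4/d}D+CN_\phi+\eta^3r^{-10}.\tag{6.4}$$
Let $\ell=v^3(r^{-2}m+2\eta^2r^{-2-\kappa})$ in the near phase, and $\ell=0$ in the far phase. Then
$$\Xi+\mathfrak r\le Cv^{-3}(D+\ell+K),\qquad\ell\le Cv^3\eta^2r^{-2}.\tag{6.5}$$

Since $p\le4$, separating the cases $|z|\le|W|$ and $|z|>|W|$ gives $|G|\le C(r^{-2}|z|+r^{-1}|z|^{p/2})$. Put
$$I=\Phi(z+W)-\Phi(z)-\Phi(W)-F(W)\cdot z,\qquad\mathcal H=E(z)-\int I.$$
Since $\partial_zI=G$, we have
$$\|G\|_2+\|f\|_{H^1}\le C\sqrt\Xi/r,\qquad\int|I|\le C\big(r^{-2}m+r^{-1}\sqrt{mq}\big)\le C\,\Xi.\tag{6.6}$$
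Also $\mathcal N:=\partial_WI=F(z+W)-F(W)-F'(W)z$ satisfies $|\mathcal N|\le C|z|^2(|z|+|W|)^{p-3}$.

Apart from the source $f$, the equation for $z$ is Hamiltonian, with Hamiltonian $\mathcal H$. Hence
$$\mathcal H_t=\langle\nabla z,i\nabla f\rangle-\langle F(z+W)-F(W),if\rangle-\langle\mathcal N,W_t\rangle.$$
For $H^1$ solutions this follows from $\mathcal H=E(\tilde u)-E(W)+\langle\Delta W+F(W),z\rangle$. Since $\nabla I=G\cdot\nabla z+\mathcal N\cdot\nabla W$, an integration by parts gives
$$\langle\mathcal N,W_t\rangle=\langle\mathcal N,W^\flat\rangle+\big\langle G,\tfrac x{2t}\cdot\nabla z\big\rangle+\tfrac d{2t}\int I.$$
We estimate these terms using (4.1), (6.6), and the two bounds
$$|\mathcal N||W|^{1-2/d}\lesssim|z|^{1+p/2}+r^{-1}|z|^2,\qquad r^{-d/2}\int_{\Omega_t}(|z|+|W|)^{p-1}\lesssim q+v^dr^{-2}.$$
Together with $|P(z)_t|\le2\int|\mathcal G||\nabla z|$, this yields
$$r\big(|\mathcal H_t|+|P(z)_t|\big)\le Cv\big(\sqrt{D\,\Xi}+\Xi\big)\le Cv^{-1/2}(D+\ell+K).\tag{6.7}$$

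Define
$$e(t)=K+v^{-1/4}\int_{-r_0}^t(D+\ell+K)\,\frac{dt'}{|t'|}.$$
At $t=-r_0$, (6.6) gives $\int|I|=O(\lambda_*^3)$ as $\lambda_*\to0$. By (6.3), (6.7) and $|P(z)|\le2$,
$$|\mathcal H|\le Cv^{-1/4}e,\qquad|E(z)|+|P(z)|^2+\mathfrak r\le Cv^{-1/4}(e+D+\ell).\tag{6.8}$$
For large $v$, Lemma 5.1 therefore gives
$$b_t\ge cD-\tfrac1{100}\beta^2-e-\ell,\qquad\Big|\frac{\lambda_t}\lambda+\frac b{\lambda^2}\Big|\le C(D+\beta^2+e+\ell).\tag{6.9}$$
Since $|b|\le\eta$, it follows that
$$\lambda\beta_t\ge\tfrac c2D+\tfrac12\beta^2-2e-2\ell.\tag{6.10}$$

**Step 2: a barrier.** Let $h$ solve $h_t=6\ell+h^2$ with $h(-r_0)=0$. Then $h=0$ in the far phase. By (6.5) and comparison, $0\le h\le\eta/r$. We claim that
$$\mathcal B:=b+h+r\beta_+^2-100\,re>0.$$
This holds initially, since $b>0$ and $\beta^2\ge\lambda_*^2/\lambda_0>100K$.

Put $k=r\beta_+/\lambda$. From (6.9), (6.10) and $K\le e$, for large $v$,
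$$\mathcal B_t\ge98e+h^2-\tfrac1{100}\beta^2-\beta_+^2+k(\beta^2-4e)+4(1-k)\ell.$$
Consider a first zero of $\mathcal B$.

If $b\le0$ there, then $k=0$ and $|b|\le h$. So $\beta^2\le4h^2$, and $\mathcal B_t>0$.

If $b>0$ there, then $100e=\beta^2(1+1/k)+h/r$. Hence
$$\mathcal B_t\ge\Big(\frac{0.98}k+0.96k-0.07\Big)\beta^2+(0.98-0.04k)\frac hr+4(1-k)\ell.$$
This is positive when $k\le1$. When $k>1$ we have $\beta\ge1/(2r)$, so $h/r+\ell\le8\eta\beta^2$, and it is again positive.

A first zero is therefore impossible. The claim gives
$$b+h>0,\qquad100\,e\le\beta_+^2+(b+h)/r.\tag{6.11}$$

**Step 3: time integrals.** By (6.10) and (6.11), $\lambda\beta_t\ge\frac c2D-C\eta/r$. Also $|\beta|\le2\eta$ and $\frac14\le\lambda^2\le r$. So on each interval $\varrho\le r\le2\varrho$ we have $\int D\,dt\le C\eta\sqrt\varrho$. Since also $D\le4\eta^2$,
$$\int\frac Dr\,dt\le C\eta,\qquad\int_{\varrho\le r\le2\varrho}\frac{\sqrt D}r\,dt\le C\min(\eta,\varrho^{-1/4}).\tag{6.12}$$

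Let
$$\mathcal J=\int\big(\|z\|_{L^2(\Omega_t)}+\|\phi\|_{L^2(\Omega_t)}\big)\|\mathcal G\|_2\,dt.$$
We estimate it by (6.4), (6.6) and (6.12). The term $N_\phi$ contributes $O(\lambda_*\log r_0)$. This contribution, and that of the far phase, tend to zero with $\lambda_*$. The rest is at most $C\eta^2\big(L^{-1}+\eta^{2/d}\log\frac1\eta\big)$. Thus
$$\mathcal J=o(\eta^2).\tag{6.13}$$

Next choose a smooth nonincreasing $\chi$ with $\chi=1$ on $[0,\frac12]$, $\chi=0$ on $[5,\infty)$, and $\chi'\le-c$ on $[1,4]$. The local mass identity and Cauchy–Schwarz give
$$\frac d{dt}\int\chi\Big(\frac{|x|}{vr}\Big)|z|^2\le-\frac{cm}r+\frac Cr\big(D+\eta^3r^{-10}\big)+2\sqrt m\,\|\mathcal G\|_2.$$
In the near phase, the integral on the left equals $M(Q)+O(\eta)$. Hence $\int m\,dt/r\le C\eta$ over the near phase, and so $\int r\ell\,dt\le Cv^3\eta$. Since $(rh)_t\le-\frac12h+6r\ell$, we obtain
$$\int(h+\ell)\,dt\le Cv^3\eta.\tag{6.14}$$

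**Step 4: proof of (B) and (C).** Put $\tilde\lambda=\lambda e^{-C_1b}$, with $C_1$ a large constant. By (6.9), (6.11) and $\lambda^2/r=o(1)$,
$$(\log\tilde\lambda)_t\le-\frac b{\lambda^2}+C(\beta^2+e+\ell)\le-\frac{b+h}{2\lambda^2}+8h+C\ell.\tag{6.15}$$
With (6.14), this proves (B).

In the far phase, $h=\ell=0$ and $b>0$. By (6.9) and (6.11),
$$(b\lambda^{-1/2})_t\ge\lambda^{-1/2}\big(\tfrac14\beta^2-2e\big)\ge-\frac{b\lambda^{-1/2}}{50\,r}.$$
So $b\lambda^{-1/2}r^{-1/50}$ is nondecreasing.

Pass to the original frame, where $r=\tau-t$ and $\lambda^2\le r\le1$. There this quantity is initially at least $1$, so $b\ge\lambda^{3/4}$. Then (6.15) gives $(\tilde\lambda^{1/4})_t\le-c/\lambda$, and the far phase contributes at most $C\lambda_0^{1/4}$ to $\int dt/\lambda$. The near phase lasts at most $\lambda_*\lambda_0^{1/8}$, and in it $\lambda\ge\lambda_*/2$. This proves (C).

**Step 5: closing the bootstrap.** We estimate the right side of (5.1). By (6.3), $\lambda N_\phi^{1/2}=o(\eta^2)$.

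Initially, $M(z-\phi)=M(Q)+O(\eta^3)$. The forcing $\mathcal G$ changes $M(z-\phi)$ by at most $2\mathcal J$. Since $p-1\le1+p/2$, the other terms in its time derivative are bounded, in the original frame, by
$$2\int|z||\Delta\phi|+2\int|z|^{p-1}|\phi|\le C_\phi\big(1+\|z\|_p^{p/2}\big)\le C_\phi/\lambda.$$
By (C) and (6.13), $M(z-\phi)=M(Q)+o(\eta^2)$ throughout.

For $r\ge1/\eta$ we have $\lambda^2\le8\eta r$. Then (6.5) and (6.11) give $\lambda^2(e+D+\ell)\le C\eta^2$. By (6.8), $\lambda^2(|E(z)|+|\mathcal H|)=o(\eta^2)$.

For $r\le1/\eta$ we have $\lambda^2\le8$ and $\Xi\le C\eta^2(r^{-2}+\eta^{4/d})$. Integrating the first inequality in (6.7) from $t=-1/\eta$ gives
$$|E(z)|\le o(\eta^2)+Cv\eta^2\big(L^{-1}+\eta^{2/d}\log\tfrac1\eta\big)=o(\eta^2).$$

Thus $\mu=o(\eta^2)$. The rest of (A) follows from (5.3), since $\lambda^2\mathfrak r\le2\eta^3$. ∎

## 7. Aiming the beams: proof of Theorem 3

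### A continuous stopping time

Let $t_*=t_*(\mathbf p)\le-L$ be the time at which
$$\max_{[-r_0,t]}\mathfrak g=\frac{r-L}{2r_0}.$$
The left side is nondecreasing and starts at $0$. The right side is less than $\frac12$ and decreases strictly to $0$. By Proposition 6.1, $t_*$ exists and is unique. By continuous dependence on the data, it is continuous in $\mathbf p$. Moreover, $t_*=-L$ if and only if $\mathfrak g\equiv0$ on $[-r_0,t_*]$.

Lift the phase to a continuous real function with $\gamma(-r_0)=\gamma_0-\vartheta$. Define the continuous map
$$\Psi(\mathbf p)=\big(\lambda(t_*)-1,\ X(t_*),\ \gamma(t_*)+L\big)\in\mathbb R^{d+2}.$$

### Signs on the faces of (6.1)

* **The face $\tau-t_0=\lambda_0^2/\eta$.** By (A), the scale in the original frame stays above $\lambda_0/\sqrt2$. So $\lambda(t_*)>1$.
* **The faces in $x_*$.** By (A) and (C), the centre moves by less than $1$ in the original frame. So $X_j(t_*)$ has opposite signs on the faces $x_{*,j}=X_{0,j}\pm1$.
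* **The face $\tau-t_0=\lambda_0^{1/2}$.** By (B) and (C), the elapsed time in the original frame is at most $C\lambda_0^{9/8}$. So $r\ge r_0/2$ up to $t_*$. In particular $t_*<-L$, and $\mathfrak g>0$ somewhere. But $\lambda^2\le\eta r$ and $|X|\le r/2$ throughout, so $\lambda<\frac34$ at some time. By (B), $\lambda(t_*)<1$.
* **The phase.** The function $\gamma(t_*)+\vartheta$ is continuous and $2\pi$-periodic in $\vartheta$, hence bounded. So $\gamma(t_*)+L$ has opposite signs at $\vartheta=\pm\vartheta_0$ for large $\vartheta_0$.

By the Poincaré–Miranda theorem, $\Psi(\mathbf p)=0$ for some $\mathbf p$. For this $\mathbf p$, (A) and (B) give
$$\lambda\ge\tfrac45,\qquad\lambda^2\le1+\eta r,\qquad|X|\le2\eta r\qquad\text{on }[-r_0,t_*].$$
Hence $\mathfrak g\equiv0$ and $t_*=-L$. With $U$ as in Proposition 3.1, we conclude that
$$\|\tilde u(-L)-U(-L)-\phi\|_2\le C\eta.\tag{7.1}$$

### Forward in time

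Let $V$ solve (NLS) with $V(-L)=\phi$, on the interval $J=[-L,-L+T'/\lambda_*^2)$. Then $S_J(V)\le K_0$. Also $S_{[-L,1/\eta]}(V)\to0$ as $\lambda_*\to0$, because this interval shrinks to a point in the original frame. By Proposition 3.1, $S_{[1/\eta,\infty)}(U)\le C_\delta v\eta$.

We have $|F(U+V)-F(U)-F(V)|\lesssim|U|^{p-2}|V|+|U||V|^{p-2}$. Splitting $J$ at $t=1/\eta$, we see that $U+V$ solves (NLS) on $J$ with an error at most $\eta^c$ in $L^{p'}_{t,x}$.

Now $S_J(U+V)\le C(L+K_0)$, and $\eta^c\ll e^{-C(L+K_0)}$. So (7.1) and Lemma 2.1 give $S_J(\tilde u)<\infty$. In the original frame, $\tilde u$ therefore has finite $S$ on $[t_0,t_0+T')$. We may assume that $t_0>T-\epsilon$.

### Backward in time

In the original frame, $\|\tilde u(t_0)-u(t_0)\|_2\le2\delta$. By Lemma 4.1, the free evolution of this difference has $L^p$ norm $O(r_0^{-1/p})$ on $[0,t_0]$. This tends to zero with $\lambda_*$, uniformly in $\mathbf p$, while $S_{[0,t_0]}(u)$ is fixed. By Lemma 2.1, $\tilde u$ extends to $[0,t_0]$, and $\|\tilde u(0)-u(0)\|_2\le3\delta\le\epsilon$. This proves Theorem 3. ∎

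## 8. Proofs of Theorems 1 and 2

**Proof of Theorem 1.** If $T'<\infty$, we first increase $T'$ slightly, which the local theory allows. Let $K_0-1$ be the value of $S_{[0,T')}$ for the solution with datum $u^*$. Given a small $\epsilon$, take $\sigma$ from Theorem 3.

Choose $\phi\in C_c^\infty$ close to $u^*$ in $L^2$. Then (1.1) holds, and by Lemma 2.1 the solution with datum $\phi$ has $S_{[0,T')}\le K_0$. Theorem 3 gives the required datum. It can be taken in $C_c^\infty$, because finiteness of $S$ is an open condition.

If $M(u)<2M(Q)$, then $M(u^*)<M(Q)$. All such data scatter by Dodson's theorem [D], so we may take $T'=\infty$. ∎

**Proof of Theorem 2(a).** Suppose that the set of log–log data is not meagre. Since $T(\cdot)$ is lower semicontinuous, its points of continuity form a residual set. So there are integers $k,n$ and a non-meagre set of log–log data $u_0$ such that:

1. the solution with datum $u^*$ has $S_{[0,3/k]}\le k$;
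2. $|T(\cdot)-T(u_0)|<1/k$ on the ball $B(u_0,2/n)$.

Take $\sigma$ from Theorem 3, with $\epsilon=\min(1/k,1/n)$ and $K_0=k+1$. We may assume that $\sigma$ is small.

For each $\phi\in C_c^\infty$ there is $s_\phi>0$ with the following property. If the inequality in (1.1) holds at a time $t$ with $T-t\le s_\phi$, then $S\le C$ on $[t,t+\lambda_{\rm LL}(T-t)^2]$. This follows from Lemma 2.1, applied to the sum of $\phi$ and a standing wave.

For each $u_0$ as above, choose $\phi$ in a fixed countable $L^2$-dense subset of $C_c^\infty$, a rational $t'$, and an integer $j$, such that:

* the solution with datum $\phi$ has $S_{[0,3/k]}\le k+1$;
* the inequality in (1.1) holds on $[t',T(u_0))$;
* $1/j\le T(u_0)-t'\le s_\phi$ and $S_{[0,t']}(u)\le j$.

There are countably many choices. For one of them, the corresponding set $\mathcal L$ of data is dense in some ball. We may take this ball centred at a point $u_0\in\mathcal L$, with radius less than $1/n$. On $\mathcal L$, the quantity $S_{[0,t]}$ is bounded uniformly in terms of $T-t$.

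Take an $H^1$ datum $\bar u_0$ in the ball, and data $u_0^m\in\mathcal L$ with $u_0^m\to\bar u_0$ and $T(u_0^m)\to\bar T$. By the uniform bounds and Lemma 2.1, the solution with datum $\bar u_0$ exists on $[0,\bar T)$ and satisfies (1.1) with $T=\bar T$. Theorem 3 now gives a datum in $B(u_0,2/n)$ with lifespan at least
$$\bar T+2/k\ge T(u_0)+1/k.$$
This contradicts property 2. ∎

**Proof of Theorem 2(b).** Every datum that violates the conclusion lies in one of the sets
$$\mathcal F_k=\big\{u_0:\ T(u_0)\le k,\ \ S_{[0,t]}(u)\le k\,(T(u_0)-t)^{-1+1/k}\ \text{ for all }t<T(u_0)\big\}.$$
These sets are closed, by Lemma 2.1 and the lower semicontinuity of $T$.

Suppose that some $\mathcal F_k$ contains a ball inside $\{M<M(Q)+\alpha^*\}$, and take an $H^1$ datum in that ball. In the fast regime, conservation of energy gives $S_{[0,t]}\gtrsim(T-t)^{-1}$, which is excluded. So the solution is log–log, by the dichotomy of [MR, R]. By Theorem 1 the ball contains scattering data, a contradiction. Hence each $\mathcal F_k$ is nowhere dense in $\{M<M(Q)+\alpha^*\}$. ∎
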